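\documentclass[a4paper, 12pt, reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\pt}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Rf}{\mathcal{R}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Energy-critical beam equation]{Scattering for the energy-critical beam equation\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

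\begin{document}

\maketitle

\vskip5mm
\noindent
{\bf Abstract.} We study the energy-critical nonlinear beam equation, with or without a mass term, in all dimensions $d\geq5$. We show that every finite energy solution of the defocusing equation is global and scatters, and that the same is true for the focusing equation below the ground state. No symmetry is imposed. This extends the theorem of Pausader on the Levandosky--Strauss conjecture to the critical power. For solutions that are odd in one variable, the focusing threshold is doubled.

\section{Introduction}\label{sec:intro}

The beam equation describes transverse vibrations of a thin elastic body. Nonlinear versions of it were used by Bretherton \cite{Br} to study interacting dispersive waves and by McKenna--Walter \cite{MW} to model suspension bridges. With a power nonlinearity, the equation takes the form
\begin{equation}\label{eq:beam}
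      \pt_t^2u+\Delta^2u+mu+\mu|u|^{p-1}u=0,
\end{equation}
where $m\geq0$, $\mu=\pm1$, $p>1$ and $u$ is a real valued function on $\R\times\R^d$. Decay estimates for the linear equation are due to Levandosky \cite{L}.

Our interest is in the long-time behavior of large solutions. In the defocusing case $\mu=1$ with $m>0$, Levandosky--Strauss \cite{LS} found a Morawetz estimate for $d\geq5$ and conjectured that solutions scatter when $1+8/d<p<1+8/(d-4)$. Pausader proved this conjecture in \cite{P07} and treated $2\leq d\leq4$, $p>1+8/d$ in \cite{P10}. At the endpoint $p=1+8/(d-4)$, the results we know of are local in time or restricted to small data (see \cite{P07}). In particular, global existence for large data has been an open problem.

Much more is known for Schr\"odinger equations. The defocusing energy-critical problem was solved in \cite{B,CKSTT,RV,V}, and the focusing one, below the ground state, in \cite{KM,KV,Do,SZ}. For the focusing intercritical fourth-order Schr\"odinger equation, which shares with \eqref{eq:beam} the lack of a Galilean symmetry, Komada--Masaki \cite{KoMa} studied even solutions in one dimension and Komada \cite{Ko} group-invariant solutions. Inui--Komada--Nishimura \cite{IKN} recently removed the symmetry for $\dot H^{1/2}$-critical and supercritical powers. All these equations conserve the $L^2$ norm. This law has no counterpart for \eqref{eq:beam}.

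In this paper, we solve the endpoint problem. From now on,
\begin{align*}
      d\geq5,\qquad p=\frac{d+4}{d-4}.
\end{align*}
The data $(u,\pt_tu)|_{t=0}=(u_0,u_1)$ belong to the energy space $\mathcal H_m$, which is $H^2\times L^2$ if $m>0$ and $\dot H^2\times L^2$ if $m=0$. The energy
\begin{align*}
      E:=\frac12\int_{\R^d}\left(|\pt_tu|^2+|\Delta u|^2+mu^2\right)dx+\frac{\mu}{p+1}\int_{\R^d}|u|^{p+1}dx
\end{align*}
is conserved. For $\lambda>0$, the function $\lambda^{\frac{d-4}{2}}u(\lambda^2t,\lambda x)$ solves \eqref{eq:beam} with $m$ replaced by $\lambda^4m$ and has the same energy. This is why the power is called energy-critical.

The threshold in the focusing case is given by the ground state $W(x)=c_d(1+|x|^2)^{-\frac{d-4}{2}}$, where $c_d>0$ is chosen so that $\Delta^2W=W^p$. Put $\kappa:=\|\Delta W\|_{L^2}^2$. By Lieb \cite{Li}, $W$ is an optimizer of the Sobolev inequality, that is,
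\begin{align}\label{eq:Sobolev}
      \|f\|_{L^{p+1}}^{p+1}\leq\kappa^{-\frac{p-1}{2}}\|\Delta f\|_{L^2}^{p+1},\qquad f\in\dot H^2(\R^d).
\end{align}
When $m=0$ and $\mu=-1$, $W$ is a stationary solution with energy $2\kappa/d$.

We now state our results.

\begin{thm}[Main result]\label{thm:main}
Let $d\geq5$, $m\geq0$ and $(u_0,u_1)\in\mathcal H_m$. If $\mu=-1$, assume in addition that
\begin{align}\label{eq:below}
      E(u_0,u_1)<\frac{2\kappa}{d}\quad\mbox{and}\quad\|\Delta u_0\|_{L^2}^2<\kappa.
\end{align}
Then \eqref{eq:beam} has a unique global solution with $(u,\pt_tu)\in C(\R,\mathcal H_m)$ and $u\in L^{\frac{2(d+2)}{d-4}}(\R\times\R^d)$. The last norm is bounded in terms of $d$, $\mu$ and $E$ only. Furthermore, there are solutions $u^\pm$ of $\pt_t^2u^\pm+\Delta^2u^\pm+mu^\pm=0$ such that
\begin{align*}
      \lim_{t\to\pm\infty}\|(u,\pt_tu)(t)-(u^\pm,\pt_tu^\pm)(t)\|_{\mathcal H_m}=0.
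\end{align*}
\end{thm}

\begin{thm}[Odd solutions]\label{thm:odd}
Let $\mu=-1$. If $u_0$ and $u_1$ are odd in $x_1$, then Theorem \ref{thm:main} remains true with $\kappa$ replaced by $2\kappa$ in \eqref{eq:below}.
\end{thm}

\begin{rem}
\begin{enumerate}
\item For $m=0$, the solution $W$ shows that the threshold in \eqref{eq:below} is sharp. For $m>0$, the threshold is that of the massless equation, as for the critical Klein--Gordon equation \cite{IMN}.
\item Odd solutions describe a plate on the half-space $\{x_1>0\}$ with the hinged boundary condition $u=\Delta u=0$.
\end{enumerate}
\end{rem}

The proofs follow the scheme of Kenig--Merle \cite{KM}. If the theorem fails, there is a critical solution which at each time consists of a single bubble, with a scale $\lambda(t)$ and a center $x(t)$. Two difficulties arise. There is no boost symmetry with which to control $x(t)$, and there is no conserved $L^2$ norm with which to exclude finite time blow-up.

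The first one also arises in the work of Komada--Masaki \cite{KoMa}. They observed that, under a reflection symmetry, a profile which leaves the origin is accompanied by a copy of itself, whereas a critical solution has room for one profile only. We use this pairing in Lemma \ref{lem:profile} to obtain Theorem \ref{thm:odd}. As in \cite{In,Ko}, the paired profiles have to be handled by a result without symmetry, here Theorem \ref{thm:main}.

For general data, we use the conservation of momentum. Suppose that the bubble stays small during a long time interval. Then its stress tensor, integrated in time, is almost divergence-free, and below the ground state it has rank at least five. Hence a typical point visited by the bubble must be accompanied by its translates in five directions. But a single bubble needs a time $\lambda^2$ to move a distance $\lambda$, so it can fill only a set of dimension two. We turn this into a proof by estimating the entropy of the occupation measure of $x(t)$ (Proposition \ref{prop:entropy}). No additional decay of the critical solution is needed.

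After this step, only a self-similar solution with $\lambda(t)\sim\sqrt t$ remains. It is compatible with the virial identity, and this is where the second difficulty appears. We exclude it by unique continuation. The Carleman estimate we use loses a power of the large parameter, and the superlinearity of the nonlinear term compensates for the loss.

Several tools come from earlier work. Directional virial identities go back to Pausader \cite{P10}, and anisotropic dilations were used to prove their coercivity in \cite{IN,IKN,SZ}. The relation between the rank of a divergence-free matrix measure and its dimension is known from Ambrosio--Soner \cite{AS} and Arroyo-Rabasa--De Philippis--Hirsch--Rindler \cite{ADHR}; see also Serre \cite{Se}, and Stolyarov \cite{St} for a related use of the heat flow. Proposition \ref{prop:entropy} plays the role of the localized Morawetz estimate of Bourgain \cite{B}. The selection of a self-similar solution is modeled on Killip--Tao--Visan \cite{KTV}. Lemma \ref{lem:Carleman} is a variant of the Carleman estimates of Kenig--Sogge \cite{KS} and Ionescu--Kenig \cite{IK}.

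The paper proceeds as follows. Section \ref{sec:preli} contains the Strichartz estimates and the perturbation theory, uniformly in $m$. In Section \ref{sec:variational}, we prove two coercivity lemmas. Section \ref{sec:profile} extracts a profile or a pair of profiles, and Section \ref{sec:cc} produces the critical solution. In Section \ref{sec:rigidity1}, we prove the entropy estimate and reduce the problem to a self-similar solution. In Section \ref{sec:rigidity2}, we exclude that solution and prove the theorems.

\section{Preliminaries}\label{sec:preli}

Let $F(u):=|u|^{p-1}u$, $\omega=\omega_m:=(\Delta^2+m)^{1/2}$ and $w:=\omega u+i\pt_tu$. Then $(u,\pt_tu)\in\mathcal H_m$ if and only if $w\in L^2$, and \eqref{eq:beam} becomes
\begin{align}\label{eq:w}
      i\pt_tw=\omega w+\mu F(u),\qquad u=\omega^{-1}\re w.
\end{align}
We call both $u$ and $w$ the solution and write $E_m(w)$ for the energy. For a sequence $\{m_n\}$, we put $\omega_n:=\omega_{m_n}$. By dominated convergence, the map $(m,w)\mapsto(u,\sqrt m\,u)$ is continuous from $[0,\infty)\times L^2$ to $\dot H^2\times L^2$. The word \emph{symmetry} refers to the maps
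\begin{align*}
      (m,w)\mapsto(\lambda^4m,\lambda^{d/2}w(x_0+\lambda\,\cdot)),\qquad\lambda>0,\ x_0\in\R^d.
\end{align*}
We denote the usual Littlewood--Paley projections by $P_N$, $P_{\leq N}$, $P_{>N}$, and fix
\begin{align*}
      q=\frac{2(d+2)}{d-4},\quad a=\frac qp=\frac{2(d+2)}{d+4},\quad b=a'=\frac{2(d+2)}{d},\quad\theta=\frac{1}{2(p+1)}.
\end{align*}
The following norms on $I\times\R^d$ are invariant under scaling:
\begin{align*}
      \|u\|_{X_m(I)}:=\|u\|_{L^q}+m^\theta\|u\|_{L^{p+1}},\qquad
      \|G\|_{N_m(I)}:=\|G\|_{L^a}+m^{p\theta}\|G\|_{L^{(p+1)/p}}.
\end{align*}
Here and below, a term with the factor $m^\theta$ or $m^{p\theta}$ is zero if $m=0$.

\begin{lem}[Strichartz estimate]\label{lem:Strichartz}
If $i\pt_tw=\omega_mw+G$ on $I\ni t_0$, then
\begin{align*}
      \|w\|_{L_t^\infty L_x^2}+\|\omega_m^{-1}w\|_{X_m(I)}\lesssim\|w(t_0)\|_{L^2}+\|G\|_{N_m(I)}
\end{align*}
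uniformly in $m\geq0$. If $m=0$, the right side also controls $\|w\|_{L^b(I\times\R^d)}$.
\end{lem}

\noindent
{\bf Proof.} For $m=0$, we have $\omega=-\Delta$, and the claim follows from the Strichartz estimates for the Schr\"odinger equation \cite{KT} and the Sobolev embedding. Otherwise we may assume $m=1$. The eigenvalues of the Hessian of $(1+|\xi|^4)^{1/2}$ are comparable to $\min\{1,|\xi|^2\}$. Thus stationary phase gives $\|P_Ne^{-it\omega}\|_{L^1\to L^\infty}\lesssim(\min\{1,N^2\}|t|)^{-d/2}$. By \cite{KT} and the Bernstein inequality,
\begin{align}\label{eq:dyadic}
      \|P_Ne^{-it\omega}f\|_{L^s_{t,x}}\lesssim\min\{1,N\}^{-\frac2s}N^{\frac d2-\frac{d+2}{s}}\|P_Nf\|_{L^2},\qquad b\leq s<\infty.
\end{align}
For $N\leq1$ and $s\in\{p+1,q\}$, the total power of $N$ is positive. For $N>1$, the operator $\omega^{-1}$ contributes $N^{-2}$, after which the power is zero for $s=q$ and negative for $s=p+1$. The Littlewood--Paley inequality gives the homogeneous estimate. The dual of \eqref{eq:dyadic}, with $s=p+1$ for $N\leq1$ and $s=b$ for $N>1$, gives $\|\int e^{it\omega}G\,dt\|_{L^2}\lesssim\|G\|_{N_1}$. We conclude by the Christ--Kiselev lemma \cite{CK}.
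\qed

\begin{prop}[Local theory and perturbation]\label{prop:local}
The following statements hold with constants independent of $m$.
\begin{enumerate}[(i)]
\item For $t_0\in[-\infty,\infty]$ and $\phi\in L^2$, there is a unique maximal solution $w\in C(I,L^2)$ such that $e^{it\omega}w(t)\to\phi$ as $t\to t_0$ and $u$ has finite $X_m$ norm near $t_0$ and on compact subintervals of $I$. Its energy is constant. If the $X_m$ norm is finite near $\sup I$, then $\sup I=\infty$ and $e^{it\omega}w(t)$ converges in $L^2$ as $t\to\infty$. The same holds at $\inf I$.
\item There is $\delta_{sd}>0$ such that, if $\|\omega^{-1}\re e^{-it\omega}\phi\|_{X_m(J)}\leq\delta_{sd}$ for an interval $J\ni t_0$, then $J\subset I$ and $\|u\|_{X_m(J)}\leq2\delta_{sd}$.
\item Let $\tilde w$ solve \eqref{eq:w} on $J\ni t_0$ with an additional term $e$, and let $\|\tilde u\|_{X_m(J)}\leq A$. If $\delta:=\|e\|_{N_m(J)}+\|w(t_0)-\tilde w(t_0)\|_{L^2}$ is sufficiently small depending on $A$, then $w$ exists on $J$ and
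$\|u-\tilde u\|_{X_m(J)}+\|w-\tilde w\|_{L^\infty_tL^2_x}\lesssim_A\delta$.
\end{enumerate}
\end{prop}

\noindent
{\bf Proof.} The H\"older inequality gives
\begin{align*}
      \|F(u)-F(v)\|_{N_m}\lesssim(\|u\|_{X_m}+\|v\|_{X_m})^{p-1}\|u-v\|_{X_m}.
\end{align*}
With Lemma \ref{lem:Strichartz}, the usual contraction and subdivision arguments apply (see \cite{P07} and \cite[Section 2]{KoMa}). Regarding $mu\in L_t^1L_x^2$ as a forcing term of the massless equation, we also find
\begin{align}\label{eq:Lb}
      \Delta u,\ \pt_tu\in L^b(J\times\R^d)\quad\mbox{for compact }J\subset I.
\end{align}
Since $F(u)\in L^a$, the energy identity follows by mollification. It also shows that a solution in $C(J,\mathcal H_m)\cap L^q$ has finite $X_m$ norm on a compact $J$, because $u\in L_t^\infty L_x^{p+1}$.
\qed \\

Since scaling changes $m$, we need two statements in which $m$ varies. Let $m_n\to m\in[0,\infty)$ and $\tau_n\to\tau\in[-\infty,\infty]$ with $\tau_n\in\R$. We call $\psi(x)$ or $G(t,x)$ \emph{nice} if its spatial Fourier transform is smooth and compactly supported away from $\xi=0$. By stationary phase, a nice $\psi$ satisfies
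\begin{align}\label{eq:nice}
      \|e^{-it\omega_n}\psi\|_{L^s}+\|\omega_n^{-1}e^{-it\omega_n}\psi\|_{L^s}\lesssim_\psi(1+|t|)^{-d(\frac12-\frac1s)},\qquad s\geq2,
\end{align}
uniformly in $n$. By dominated convergence, these two sequences converge in $L^s(\R^{1+d})$ for $b\leq s<\infty$.

\begin{lem}[Strong continuity]\label{lem:strong}
Let $w$ be the solution with mass $m$ and data $\phi$ at $\tau$, in the sense of Proposition \ref{prop:local} (i). Suppose that $\|u\|_{X_m(J)}<\infty$ for an interval $J$ containing all $\tau_n$. Let $\phi_n\to\phi$ in $L^2$, and let $w_n$ be the solution with mass $m_n$ and $w_n(\tau_n)=e^{-i\tau_n\omega_n}\phi_n$. Then $w_n$ exists on $J$ for large $n$, and $w_n\to w$ in $L^2$ locally uniformly in $t$. Moreover, $u_n\to u$ in $L^q(J\times\R^d)$ and $m_n^\theta u_n\to m^\theta u$ in $L^{p+1}(J\times\R^d)$.
\end{lem}

\noindent
{\bf Proof.} Choose nice $\psi$ and $G$ with $\|\psi-\phi\|_{L^2}+\|G-F(u)\|_{N_m(J)}\leq\delta$, and put
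\begin{align*}
      \tilde w_n(t):=e^{-it\omega_n}\Big(\psi-i\mu\int_{\tau_n}^te^{is\omega_n}G(s)ds\Big).
\end{align*}
As in \eqref{eq:nice}, $\tilde w_n$ converges in $L^2$ locally uniformly in $t$, and $\tilde u_n$ converges in $L^q\cap L^{p+1}$. By Lemma \ref{lem:Strichartz}, the limits are within $O(\delta)$ of $w$ in $L_t^\infty L_x^2$ and of $u$ in $X_m(J)$. Hence $\limsup_n\|G-F(\tilde u_n)\|_{N_{m_n}(J)}\lesssim_u\delta$. Apply Proposition \ref{prop:local} (iii) and let $\delta\to0$.
\qed

\begin{lem}[Weak continuity]\label{lem:weak}
Let $R_n\rightharpoonup0$ in $L^2$. Suppose that the solutions with mass $m_n$ and $w_n(\tau_n)=e^{-i\tau_n\omega_n}R_n$ are global with $\sup_n\|u_n\|_{X_{m_n}(\R)}<\infty$. Then $u_n\to0$ in $L^2_{\rm loc}(\R^{1+d})$.
\end{lem}

\noindent
{\bf Proof.} The sequence $(u_n,\pt_tu_n)$ is bounded in $L_t^\infty(\dot H^2\times L^2)$. Along a subsequence, $u_n$ converges in $L^2_{\rm loc}$ and a.e.\ to some $u\in X_m(\R)$, and $F(u_n)\rightharpoonup F(u)$ in $L^a$. Test the Duhamel formula against a nice $\psi$. Since $e^{-is\omega_n}\psi$ converges in $L^b$, we obtain
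\begin{align*}
      u(t)=\omega^{-1}\re\Big(-i\mu\int_\tau^te^{-i(t-s)\omega}F(u(s))ds\Big).
\end{align*}
Applying Lemma \ref{lem:Strichartz} successively on intervals where $\|u\|_{X_m}$ is small, we get $u=0$.
\qed

\section{Variational analysis}\label{sec:variational}

We treat the two theorems together by means of an index $k\in\{1,2\}$, where $k=2$ is used only for $\mu=-1$. Let $\Rf$ be the reflection $x_1\mapsto-x_1$. Put $L^2_{(1)}:=L^2$ and $L^2_{(2)}:=\{w\in L^2\mid w\circ\Rf=-w\}$. For $k=2$, we allow only those symmetries for which $x_0$ is orthogonal to $e_1$.

If $f\in\dot H^2$ is odd in $x_1$, then $|f|\leq(-\Delta)^{-1}(1_{\{x_1>0\}}|\Delta f|)$ on $\{x_1>0\}$, because the Green function of the half-space lies between zero and the Newton kernel. By \eqref{eq:Sobolev}, we therefore have for $w\in L^2_{(k)}$ (cf.\ \cite{vdV})
\begin{align}\label{eq:Sobolev_k}
      \|u\|_{L^{p+1}}^{p+1}\leq(k\kappa)^{-\frac{p-1}{2}}\|\Delta u\|_{L^2}^{p+1}.
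\end{align}
If $\mu=1$, we set $\mathcal E_1:=\infty$ and $\A_1:=[0,\infty)\times L^2$. If $\mu=-1$, we set $\mathcal E_k:=2k\kappa/d$ and
\begin{align*}
      \A_k:=\{(m,w)\in[0,\infty)\times L^2_{(k)}\mid E_m(w)<\mathcal E_k,\ \|\Delta u\|_{L^2}^2<k\kappa\}.
\end{align*}

\begin{lem}[Coercivity I]\label{lem:coercivity1}
Let $w\in L^2_{(k)}$. If $\mu=1$ or $\|\Delta u\|_{L^2}^2\leq k\kappa$, then $\|w\|_{L^2}^2\leq\frac d2E_m(w)$. Consequently, for $L<\mathcal E_k$, the set $\A_k\cap\{E_m(w)\leq L\}$ is closed and invariant under the flow.
\end{lem}

\noindent
{\bf Proof.} The case $\mu=1$ is clear. If $\mu=-1$, then \eqref{eq:Sobolev_k} gives $\|u\|_{L^{p+1}}^{p+1}\leq\|\Delta u\|_{L^2}^2\leq\|w\|_{L^2}^2$, and we use $\frac12-\frac1{p+1}=\frac2d$. On the set in question, we thus have $\|\Delta u\|_{L^2}^2\leq dL/2<k\kappa$. The last claim follows by continuity.
\qed \\

For $\epsilon\geq0$, we define the \emph{stress matrix} $B_\epsilon=B_\epsilon(m,w)$ by
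\begin{align*}
      (B_\epsilon)_{ij}&:=2\int\Delta u\,\pt_i\pt_ju\,dx+\delta_{ij}\Big(\frac{2\mu}{d}\int|u|^{p+1}dx+\epsilon\Gamma\Big),\\
      \Gamma&:=\int\left(|\im w|^2-|\Delta u|^2-mu^2-\mu|u|^{p+1}\right)dx.
\end{align*}
It is continuous in $(m,w)$ and invariant under the symmetries. The term $\epsilon\Gamma$ is needed because $u$ may vanish at some times. For a symmetric matrix $B$, let $\sigma(B)$ be the sum of its $d-4$ smallest eigenvalues. This is a concave function of $B$. If $\sigma(B)\geq c>0$, then $\tr B\geq c$ and at least five eigenvalues are not less than $c/(d-4)$.

\begin{lem}[Coercivity II]\label{lem:coercivity2}
Let $\K\subset\A_k$ be a compact set on which $w\neq0$. Then there are $\epsilon,c>0$ such that $\sigma(B_\epsilon)\geq c$ on $\K$.
\end{lem}

\noindent
{\bf Proof.} We first show that $\sigma(B_0)>0$ if $u\neq0$. The matrix $D_{ij}:=\int\Delta u\,\pt_i\pt_ju\,dx$ is positive definite, so the case $\mu=1$ is trivial. Let $\mu=-1$. Write the eigenvalues of $D$ as $k\kappa z_i/d$ with $z_1\leq\dots\leq z_d$, and put $y:=\|u\|_{L^{p+1}}^{p+1}/(k\kappa)\in(0,1]$. The eigenvalues of $B_0$ are $2k\kappa(z_i-y)/d$.

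Let $T$ be the positive multiple of $D^{-1/4}$ with determinant one. If $k=2$, it commutes with $\Rf$. Since $|T\xi|^4\leq|\xi|^2|T^2\xi|^2$,
\begin{align*}
      \|\Delta(u\circ T)\|_{L^2}^2\leq\tr(T^4D)=k\kappa(z_1\cdots z_d)^{1/d}.
\end{align*}
Applying \eqref{eq:Sobolev_k} to $u\circ T$, we get $y\leq(z_1\cdots z_d)^{\frac1{d-4}}\leq\alpha\beta^{\frac4{d-4}}$, where $\alpha$ is the mean of $z_1,\dots,z_{d-4}$ and $\beta$ is the mean of the other four. The condition $E_m(w)<\mathcal E_k$ implies
\begin{align}\label{eq:energy_z}
      4\beta-(d-4)(y-\alpha)<4.
\end{align}
If $\alpha\leq y$, then $\beta\geq1$ and
\begin{align*}
      (d-4)(y-\alpha)\leq(d-4)\,y\,(1-\beta^{-\frac4{d-4}})\leq4\log\beta\leq4(\beta-1),
\end{align*}
contrary to \eqref{eq:energy_z}. Hence $\alpha>y$, which means $\sigma(B_0)>0$.

Where $u=0$, we have $B_0=0$ and $\Gamma=\|w\|_{L^2}^2$. So there is $c_1>0$ such that $\sigma(B_0)$ has a positive lower bound on the compact set $\K\cap\{\Gamma\leq c_1\}$. As $\sigma(B_\epsilon)=\sigma(B_0)+(d-4)\epsilon\Gamma$, any small $\epsilon>0$ works.
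\qed

\section{Profile decomposition}\label{sec:profile}

One step of the decomposition of Bahouri--G\'erard \cite{BG} is enough for our purpose. Alternative (b) below is the pairing of \cite{KoMa}.

\begin{lem}[Profile decomposition]\label{lem:profile}
Let $m_n\geq0$, and let $\{f_n\}\subset L^2_{(k)}$ be bounded with $\|\omega_n^{-1}\re e^{-it\omega_n}f_n\|_{X_{m_n}(\R)}\geq\delta_{sd}$. After applying symmetries and passing to a subsequence, $m_n\to m<\infty$ and there are $\tau_n\to\tau\in[-\infty,\infty]$ and $\phi^1\neq0$ such that
\begin{align*}
      e^{i\tau_n\omega_n}f_n=\sum_{j=1}^{J}\phi^j(\cdot-x_n^j)+R_n,\qquad R_n\in L^2_{(k)},\qquad R_n(\cdot+x_n^j)\rightharpoonup0.
\end{align*}
Here one of the following holds:
\begin{enumerate}[(a)]
\item $J=1$, $x_n^1=0$ and $\phi^1\in L^2_{(k)}$;
\item $k=J=2$, $x_n^1=-x_n^2=y_ne_1$ with $|y_n|\to\infty$, and $\phi^2=-\phi^1\circ\Rf$.
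\end{enumerate}
Moreover,
\begin{align}
      \|f_n\|_{L^2}^2&=J\|\phi^1\|_{L^2}^2+\|R_n\|_{L^2}^2+o(1),\label{eq:dec1}\\
      E_{m_n}(f_n)&=JE_{m_n}(e^{-i\tau_n\omega_n}\phi^1)+E_{m_n}(e^{-i\tau_n\omega_n}R_n)+o(1).\label{eq:dec2}
\end{align}
\end{lem}

\noindent
{\bf Proof.} By scaling, we may assume that $m_n\equiv0$ or $m_n\equiv1$. In the first case, let $N_0=0$. In the second, use \eqref{eq:dyadic} to fix $N_0>0$ so small that the frequencies $N<N_0$ contribute at most $\delta_{sd}/4$ to the $X_1$ norm, and the frequencies $N>1/N_0$ contribute at most $\delta_{sd}/4$ to its $L^{p+1}$ part. Put
\begin{align*}
      \eta_n:=\sup_{N\geq N_0}N^{-d/2}\|P_Ne^{-it\omega}f_n\|_{L^\infty_{t,x}}.
\end{align*}
We claim that $\eta_n\gtrsim1$. Let $g_n:=e^{-it\omega}f_n$ if $m_n=0$, and $g_n:=P_{>1}e^{-it\omega}f_n$ if $m_n=1$. This sequence is bounded in $L^b_{t,x}$. With the spatial maximal function $\mathcal M$,
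\begin{align*}
      |\omega^{-1}g_n|\lesssim\sum_N\min\{N^{-2}\mathcal Mg_n,\ \eta_nN^{\frac{d-4}2}\}\lesssim\eta_n^{4/d}(\mathcal Mg_n)^{\frac{d-4}{d}}.
\end{align*}
Since $q(d-4)/d=b$, we get $\|\omega^{-1}g_n\|_{L^q}\lesssim\eta_n^{4/d}$. If $m_n=1$, the finitely many remaining dyadic pieces are bounded by a positive power of $\eta_n$, by interpolation between $L^b$ and $L^\infty$. This proves the claim.

Choose $N_n\geq N_0$, a time $-\tau_n$ and a point $x_n$ at which the supremum is almost attained, and rescale so that $N_n=1$. The new masses are bounded, and along a subsequence $e^{i\tau_n\omega_n}f_n(\cdot+x_n)\rightharpoonup\phi^1\neq0$. If $k=1$, we translate $x_n$ to zero and obtain (a). If $k=2$, we can arrange $x_n=y_ne_1$. When $y_n$ is bounded, we replace it by zero and obtain (a) again. When $|y_n|\to\infty$, oddness gives $e^{i\tau_n\omega_n}f_n(\cdot-x_n)\rightharpoonup-\phi^1\circ\Rf$, and we obtain (b).

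Identity \eqref{eq:dec1} follows from the weak convergence. It remains to split the potential energy. If $\tau$ is finite, then $\omega_n^{-1}e^{-i\tau_n\omega_n}\phi^j$ converges in $L^{p+1}$, and we apply the Brezis--Lieb lemma \cite{BL} at each $x_n^j$. If $\tau=\pm\infty$, this function tends to zero in $L^{p+1}$ by \eqref{eq:nice} and density.
\qed

\section{Concentration compactness}\label{sec:cc}

For $L<\mathcal E_k$, let $C_k(L)$ be the supremum of $\|u\|_{X_m(I)}$ over all $m\geq0$ and all maximal solutions with $(m,w(t))\in\A_k$ and $E_m(w)\leq L$. We put
\begin{align*}
      L_k^*:=\sup\{L<\mathcal E_k\mid C_k(L)<\infty\}.
\end{align*}
Proposition \ref{prop:local} (ii) and Lemma \ref{lem:coercivity1} show that $L_k^*>0$. Our goal is $L_k^*=\mathcal E_k$. In this section, we assume that
\begin{align}\label{eq:fail}
      L_k^*<\mathcal E_k,\qquad\mbox{and}\qquad L_1^*=\mathcal E_1\ \mbox{ if }k=2.
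\end{align}

\begin{lem}[Concentration compactness]\label{lem:PS}
Assume \eqref{eq:fail}. Let $w_n$ be maximal solutions on $I_n\ni0$ with $(m_n,w_n(0))\in\A_k$ and $\limsup_nE_{m_n}(w_n)\leq L_k^*$. Suppose that the $X_{m_n}$ norms of $u_n$ on $I_n\cap\{t\geq0\}$ and on $I_n\cap\{t\leq0\}$ both tend to infinity. Then, up to symmetries, $(m_n,w_n(0))$ has a subsequence which converges in $[0,\infty)\times L^2$.
\end{lem}

\noindent
{\bf Proof.} By Proposition \ref{prop:local} (ii), Lemma \ref{lem:profile} applies to $f_n=w_n(0)$. We translate time so that $f_n$ is the value at $t=\tau_n$. Suppose that (b) holds, or that (a) holds and $\|R_n\|_{L^2}$ stays away from zero along a subsequence. We will reach a contradiction.

If $\mu=-1$, then \eqref{eq:dec1} and Lemma \ref{lem:coercivity1} give
\begin{align*}
      J\|\phi^1\|_{L^2}^2+\|R_n\|_{L^2}^2\leq\tfrac d2L_k^*+o(1)<k\kappa.
\end{align*}
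In case (b), this implies $\|\phi^1\|_{L^2}^2<\kappa$. Hence, for either sign, the energy of each piece in \eqref{eq:dec2} is at least $2/d$ times its squared $L^2$ norm. Therefore the remainder belongs to $\A_k$, with energy at most $L_k^*-c$ for some $c>0$. In case (a), the same is true for the profile. In case (b), each profile belongs to $\A_1$, with energy at most $L_2^*/2+o(1)$, and $L_2^*/2<\mathcal E_1=L_1^*$.

It follows that the solutions $r_n$ of \eqref{eq:beam} with data $e^{-i\tau_n\omega_n}R_n$ at $\tau_n$ are global with bounded norms. The solutions $v^j$ with mass $m$ and data $\phi^j$ at $\tau$ are also global with finite norms. Let $v_n^j$ be the solution with mass $m_n$ and data $e^{-i\tau_n\omega_n}\phi^j$ at $\tau_n$, and set
\begin{align*}
      \tilde u_n:=\sum_{j=1}^Jv_n^j(t,x-x_n^j)+r_n.
\end{align*}
By Lemma \ref{lem:strong}, $v_n^j$ converges in $L^q$ and $m_n^\theta v_n^j$ converges in $L^{p+1}$. By Lemma \ref{lem:weak}, $r_n(t,x+x_n^j)\to0$ in $L^2_{\rm loc}$. Use the inequality
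\begin{align*}
      |F(y+z)-F(y)-F(z)|\lesssim|y||z|^{p-1}+|y|^{p-1}|z|
\end{align*}
and approximate the above limits by bounded functions with compact support. We find that $\tilde u_n$ solves \eqref{eq:beam} up to an error which tends to zero in $N_{m_n}(\R)$. Since $\tilde u_n$ and $u_n$ have the same data, Proposition \ref{prop:local} (iii) bounds the norm of $u_n$. This is the desired contradiction.

Thus (a) holds and $R_n\to0$ in $L^2$. If $\tau=\infty$, then the free evolution has a vanishing norm on $[\tau_n,\infty)$, by \eqref{eq:nice} and density. This contradicts Proposition \ref{prop:local} (ii). The case $\tau=-\infty$ is the same. So $\tau$ is finite and $f_n\to e^{-i\tau\omega}\phi^1$.
\qed \\

We say that a maximal solution $w$ on $I$ is \emph{almost periodic} if there are a compact set $\K\subset\A_k$, on which $w\neq0$, and functions $\lambda:I\to(0,\infty)$, $x:I\to\R^d$ such that
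\begin{align}\label{eq:AP}
      \left(m\lambda(t)^4,\ \lambda(t)^{d/2}w(t,x(t)+\lambda(t)\,\cdot)\right)\in\K\qquad\mbox{for all }t\in I.
\end{align}

\begin{prop}[Critical solution]\label{prop:critical}
Under \eqref{eq:fail}, an almost periodic solution exists.
\end{prop}

\noindent
{\bf Proof.} Take solutions with energy at most $L_k^*+1/n$ and norm at least $n$. After a time translation, they satisfy the hypotheses of Lemma \ref{lem:PS}. By Lemmas \ref{lem:coercivity1} and \ref{lem:strong}, the limit of the data generates a solution $w$ in $\A_k$ with $0<E_m(w)\leq L_k^*$ and with infinite norm in both time directions. Lemma \ref{lem:PS} now applies to $w(t_n)$ for any sequence $t_n\in I$.

Choose $\lambda(t)$ so that half of $\|\hat w(t)\|_{L^2}^2$ lies in $\{|\xi|\leq1/\lambda(t)\}$. Choose an allowed translation $x(t)$ at which the $L^2$ norm of $w(t)$ on the ball of radius $\lambda(t)$ is at least half of its supremum. Along a subsequence, these parameters differ from those given by Lemma \ref{lem:PS} by a bounded sequence of symmetries. Hence the normalized orbit is precompact. The energy is a positive constant on its closure, so $w\neq0$ there.
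\qed \\

We record some properties of an almost periodic solution, as in \cite{KTV}. By Lemma \ref{lem:strong}, the solutions with data in $\K$ exist on a common interval $[-\delta,\delta]$. They form a compact subset of $L^q([-\delta,\delta]\times\R^d)$, and their values form a compact subset of $L^2\setminus\{0\}$. The symmetries which map a point of one compact subset of $L^2\setminus\{0\}$ into another such subset form a bounded family. Therefore
\begin{align}\label{eq:constancy}
      |s-t|\leq\delta\lambda(t)^2\ \Longrightarrow\ s\in I,\quad\lambda(s)\sim\lambda(t),\quad|x(s)-x(t)|\lesssim\lambda(t).
\end{align}
By \eqref{eq:constancy}, $\inf_{s\in I}(\lambda(s)^2+|t-s|)\sim\lambda(t)^2$. After enlarging $\K$, we may and will assume that \emph{$\lambda^2$ is $1$-Lipschitz} and that $x(t)$ is piecewise constant.

\section{Rigidity I: the motion of the center}\label{sec:rigidity1}

Let $w$ be an almost periodic solution. Fix $\epsilon$ and $c$ as in Lemma \ref{lem:coercivity2}, and write $B(t):=B_\epsilon(m,w(t))$. The constants in this section depend on $\K$, but not on $m$ or on the time interval. We write $A:B=\sum A_{ij}B_{ij}$.

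\begin{lem}[Localized virial identity]\label{lem:virial}
There is a bounded function $\varpi$ on $(0,\infty)$, with $\varpi(s)\geq\min\{s,1\}$ and $\varpi(s)\to0$ as $s\to0$, which has the following property. Let $r>0$, and let $Y$ be a smooth vector field whose derivatives of orders $0,\dots,3$ are bounded by $1$. Then there is a locally absolutely continuous function $M$ on $I$ such that
\begin{align*}
      |M(t)|\leq r^2\varpi(\lambda(t)/r),\qquad
      \left|M'(t)-B(t):\nabla Y(x(t)/r)\right|\leq\varpi(\lambda(t)/r).
\end{align*}
\end{lem}

\noindent
{\bf Proof.} By scaling, let $r=1$. Put $h:=P_{>1}u$, $l:=P_{\leq1}u$ and
\begin{align*}
      \V:=Y\cdot\nabla+(\tfrac12-\epsilon)\dv Y,\qquad M:=-\langle\pt_th,\V h\rangle.
\end{align*}
We write $o(1)$ for a quantity which is uniformly bounded and tends to zero as $\lambda(t)\to0$, uniformly in $t$ and $Y$. By \eqref{eq:AP},
\begin{align*}
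      \|h\|_{H^1}+\|\Delta l\|_{L^2}+\|\pt_tl\|_{L^2}+\sqrt m\|l\|_{L^2}+\|P_{\leq1}F(u)\|_{L^{(p+1)/p}}=o(1).
\end{align*}
In particular, $M=o(1)$. The operator $Y\cdot\nabla+\frac12\dv Y$ is skew-symmetric. Commuting it with $\Delta$, we obtain
\begin{align*}
      M'=&\ 2\sum_{i,j}\int\pt_iY_j\,\Delta h\,\pt_i\pt_jh+\epsilon\int\dv Y\left(|\pt_th|^2-|\Delta h|^2-mh^2\right)\\
      &+\mu\langle P_{>1}F(u),\V h\rangle+O(\|\Delta h\|_{L^2}\|h\|_{H^1}).
\end{align*}
This is justified by working with $P_{\leq N}h$ and letting $N\to\infty$, since $F(u)\in L^a$ and $h,\nabla h\in L^b$ on compact time intervals by \eqref{eq:Lb}. Next,
\begin{align*}
      \langle P_{>1}F(u),\V h\rangle
      =\Big(\frac2d-\epsilon\Big)\int\dv Y|u|^{p+1}-\langle F(u),\V l\rangle-\langle\V^*P_{\leq1}F(u),h\rangle.
\end{align*}
The last two terms are $o(1)$ by the Bernstein and H\"older inequalities. In the quadratic terms, we may replace $h$ by $u$ at the cost of $o(1)$. Finally, all the densities are tight at scale $\lambda(t)$ around $x(t)$ by \eqref{eq:AP}. So we may replace $\nabla Y(x)$ by $\nabla Y(x(t))$, again at the cost of $o(1)$.
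\qed \\

The next estimate is the main point of the paper.

\begin{prop}[Entropy estimate]\label{prop:entropy}
Let $J\subset I$ be a compact interval on which $\lambda(t)^2\leq|J|$. Then
\begin{align*}
      \frac1{|J|}\int_J\log\Big(1+\frac{|J|}{\lambda(t)^2}\Big)dt\leq C.
\end{align*}
\end{prop}

\noindent
{\bf Proof.} By scaling, let $|J|=1$, and denote the left side by $\Lambda$. Let $g_s$ be the centered Gaussian density with covariance $s\,\mathrm{Id}$. For $0\leq\tau\leq1$, put $G(\tau,t,x):=g_{\tau+\lambda(t)^2}(x-x(t))$ and
\begin{align*}
      \rho:=\int_JG\,dt,\qquad S:=\int_JB(t)G\,dt,\qquad A:=\frac S\rho,\qquad z:=\nabla\log\rho.
\end{align*}
Both $\rho$ and $S$ solve the heat equation $\pt_\tau=\frac12\Delta$. By concavity, $A$ takes values in a fixed compact set of symmetric matrices on which $\sigma\geq c$. We also define
\begin{align*}
      \I(\tau):=\int\rho|z|^2dx,\qquad\D(\tau):=\int\rho|\nabla A|^2dx,\qquad\beta(\tau):=\int_J\frac{dt}{\tau+\lambda(t)^2}.
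\end{align*}
Note that $\int_0^1\beta\,d\tau=\Lambda$. Since $\lambda$, $1/\lambda$ and $x(t)$ are bounded on $J$, all the integrands below have Gaussian decay in $x$. We compare a lower and an upper bound for $\int_0^1\I\,d\tau$. \\

{\bf Step 1: lower bound.} The entropy $H(\tau):=-\int\rho\log\rho\,dx$ satisfies $H'=\I/2$. We have $H(1)\geq0$ because $\rho(1,\cdot)\leq1$. By \eqref{eq:constancy}, for every $t\in J$,
\begin{align*}
      \rho(0,x)\gtrsim\lambda(t)^{2-d}\exp\left(-C|x-x(t)|^2/\lambda(t)^2\right).
\end{align*}
Inserting this into $H(0)=-\int_J\int G\log\rho\,dxdt$, we get $H(0)\leq(d-2)\int_J\log\lambda\,dt+C$. Hence
\begin{align}\label{eq:lower}
      \int_0^1\I\,d\tau\geq(d-2)\Lambda-C.
\end{align}

{\bf Step 2: use of the rank.} Let $\langle\,\cdot\,\rangle$ denote the average in $t$ with respect to the probability density $G/\rho$, for fixed $(\tau,x)$. Then $z=\langle\nabla\log G\rangle$, and $\nabla z$ is the sum of $\langle\nabla^2\log G\rangle$ and the covariance matrix of $\nabla\log G$. Therefore
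\begin{align}\label{eq:LiYau}
      \I\leq d\beta,\qquad\nabla z\geq-\left\langle(\tau+\lambda^2)^{-1}\right\rangle\mathrm{Id}.
\end{align}
Put $\Pi:=\eta(A^2+\eta)^{-1}$. Five eigenvalues of $A$ are bounded away from zero, so we can fix $\eta>0$ such that $\tr\Pi\leq d-4$. Moreover, $\Pi\geq0$, $\mathrm{Id}-\Pi\leq A^2/\eta$ and $|\nabla\Pi|\lesssim|\nabla A|$. Integration by parts and \eqref{eq:LiYau} give
\begin{align*}
      \int\rho\,z\cdot\Pi z=-\int\rho\,\Pi:\nabla z-\int\rho\,z\cdot\dv\Pi\leq(d-4)\beta+C(\beta\D)^{1/2}.
\end{align*}
For the complementary part, we use $\rho Az=\dv S-\rho\dv A$. Altogether,
\begin{align}\label{eq:Fisher}
      \I\leq\Big(d-\frac72\Big)\beta+C\D+C\int\frac{|\dv S|^2}{\rho}dx.
\end{align}
The heat equation gives $\frac{d}{d\tau}\int|S|^2/\rho\,dx=-\D$. Since $0\leq\int|S|^2/\rho\,dx\leq C$, we have
\begin{align}\label{eq:dissipation}
      \int_0^1\D\,d\tau\leq C.
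\end{align}

{\bf Step 3: use of the virial identity.} Let $r:=\sqrt\tau$ and $J_r:=\{t\in J\mid\lambda(t)\leq2r\}$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We split $\dv S=Z+Z_0$, where
\begin{align*}
      Z:=\int_J\chi(\lambda(t)/r)B(t)\nabla G\,dt.
\end{align*}
The Cauchy--Schwarz inequality gives $\int|Z_0|^2/\rho\,dx\lesssim\int_{\{\lambda\geq r\}}\lambda^{-2}dt$. The integral of this over $\tau\in(0,1)$ is $O(1)$.

To estimate $Z$ in $L^1$, take a vector field $f$ with $|f|\leq1$. The derivatives of $Y(y):=(g_\tau*f)(ry)$ up to order three are $O(1)$, and $r\|\nabla g_{\tau+\lambda^2}-\nabla g_\tau\|_{L^1}\lesssim\lambda^2/r^2$. By Lemma \ref{lem:virial}, applied to a constant multiple of $Y$,
\begin{align*}
      r\Big|\int Z\cdot f\,dx\Big|\lesssim\Big|\int_J\chi(\lambda/r)M'\,dt\Big|+\int_{J_r}\varpi(\lambda/r)dt.
\end{align*}
We integrate by parts in $t$. We have $|M|\lesssim r^2$. As $\lambda^2$ is $1$-Lipschitz, $\pt_t\chi(\lambda/r)$ is $O(r^{-2})$, and it is supported in $\{r\leq\lambda\leq2r\}$, where $\varpi(\lambda/r)\geq1$. Hence
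\begin{align*}
      r\|Z\|_{L^1}\lesssim e(\tau):=\tau+\int_{J_r}\varpi(\lambda/r)dt.
\end{align*}
On the other hand, the Jensen inequality gives $\int|Z|^3/\rho^2dx\lesssim r^{-3}|J_r|$. It follows that
\begin{align*}
      \int\frac{|Z|^2}{\rho}dx\lesssim\tau^{-1}e(\tau)^{1/2}|J_r|^{1/2}.
\end{align*}
By the Fubini theorem and $\varpi(+0)=0$, for every $\delta_1>0$,
\begin{align*}
      \int_0^1|J_r|\frac{d\tau}{\tau}\leq\Lambda+C,\qquad\int_0^1e(\tau)\frac{d\tau}{\tau}\leq\delta_1\Lambda+C_{\delta_1}.
\end{align*}
Taking $\delta_1$ small, we see that the last term of \eqref{eq:Fisher} has integral at most $\Lambda/2+C$.

Together with \eqref{eq:Fisher} and \eqref{eq:dissipation}, this yields $\int_0^1\I\,d\tau\leq(d-3)\Lambda+C$. In view of \eqref{eq:lower}, we conclude that $\Lambda\leq C$.
\qed

\begin{cor}\label{cor:unbounded}
The scale $\lambda$ of an almost periodic solution is unbounded.
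\end{cor}

\noindent
{\bf Proof.} Suppose that $\lambda$ is bounded. Then Proposition \ref{prop:entropy} shows that $I$ is bounded. By \eqref{eq:constancy}, $\lambda(t)\to0$ at both ends of $I$. Apply Lemma \ref{lem:virial} to a field $Y$ which equals $c_0y$ near the origin, with $c_0>0$. For each fixed $r$, $M$ tends to zero at both ends, so
\begin{align*}
      \Big|\int_IB(t):\nabla Y(x(t)/r)\,dt\Big|\leq\int_I\varpi(\lambda(t)/r)dt.
\end{align*}
Letting $r\to\infty$, we get $\int_I\tr B(t)dt=0$ by dominated convergence. This is impossible because $\tr B\geq c$.
\qed

\begin{prop}[Reduction to a self-similar solution]\label{prop:reduction}
If an almost periodic solution exists, then there is a nonzero solution $w$ on $(0,\infty)$ with $m=0$ such that
\begin{align}\label{eq:selfsimilar}
      \{t^{d/4}w(t,\sqrt t\,\cdot)\mid t>0\}\quad\mbox{is precompact in }L^2.
\end{align}
\end{prop}

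\noindent
{\bf Proof.} Introduce the variable $s$ by $ds=dt/\lambda(t)^2$. By \eqref{eq:constancy} and the Lipschitz property, $s$ ranges over $\R$. The function $\ell(s):=\log\lambda^2$ is $1$-Lipschitz in $s$.

Given a sequence $s_n$, normalize the solution at $s_n$ as in \eqref{eq:AP}. Along a subsequence, the data converge in $\K$ and $\ell(s_n+\cdot)-\ell(s_n)$ converges locally uniformly to some $\ell_\infty$. By Lemma \ref{lem:strong} and \eqref{eq:constancy}, the solution with the limiting data exists for the times $t=\int_0^se^{\ell_\infty}$, $s\in\R$, and satisfies \eqref{eq:AP} with $\lambda^2=e^{\ell_\infty}$. This interval is maximal, since $\lambda\to0$ at any finite endpoint. So the limit is again almost periodic.

There is $S>0$ such that every $s\in\R$ lies within distance $S$ of a point where $\ell$ equals $\ell(s)+1$. Otherwise some limit would have $\ell_\infty\leq1$, contrary to Corollary \ref{cor:unbounded}. We thus find $s_0,s_1,\dots$ with $|s_{j+1}-s_j|\leq S$ and $\ell(s_j)=\ell(s_0)+j$. Since $|s_j-s_0|\geq j$, this sequence tends to $+\infty$ or to $-\infty$. Reversing time if necessary, we assume the former.

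For $s\geq s_0$, let $j(s)$ be the first index with $s_j\geq s$. Then $j(s)$ is non-decreasing and $|s_{j(s)}-s|\leq S$. Hence
\begin{align*}
      \ell(s')-\ell(s)\geq j(s')-j(s)-2S\geq(s'-s)/S-2S-1,\qquad s'\geq s\geq s_0.
\end{align*}
Pass to a limit along $s_n=n$. For the new solution, the outer inequality holds for all $s'\geq s$, and so $\int_{-\infty}^se^\ell\sim e^{\ell(s)}$. After a time translation, $I=(0,\infty)$ and $\lambda(t)\sim\sqrt t$. As $m\lambda^4$ is bounded, $m=0$. By \eqref{eq:constancy}, $|x(t')-x(t)|\lesssim\sqrt t$ for $t\leq t'\leq2t$. So $x(t)$ has a limit as $t\to0$. Moving this limit to the origin, we have $|x(t)|\lesssim\sqrt t$, and \eqref{eq:selfsimilar} follows.
\qed

\section{Rigidity II: the self-similar solution}\label{sec:rigidity2}

In this section, $m=0$ and $w$ is a solution on $(0,\infty)$ satisfying \eqref{eq:selfsimilar}. Neither the sign $\mu$ nor the size of the energy plays a role. With $f:=\mu F(u)$, we have
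\begin{align*}
      i\pt_tw+\Delta w=f,\qquad w=-\Delta u+i\pt_tu.
\end{align*}
We put $\gamma:=b/a=1+4/d$ and use the norms
\begin{align*}
      [g]_s:=\sup_{T>0}\|g\|_{L^s((T,2T)\times\R^d)}.
\end{align*}
The rescalings of $u$, restricted to $1\leq t\leq2$, are precompact in $L^q$, by the observation preceding \eqref{eq:constancy}. Therefore
\begin{align}\label{eq:initial}
      [w]_b+[f]_a<\infty,\qquad\lim_{R\to\infty}[1_{\{|x|>R\sqrt t\}}f]_a=0.
\end{align}
By \eqref{eq:selfsimilar}, $e^{-it\Delta}w(t)\rightharpoonup0$ both as $t\to0$ and as $t\to\infty$, and $u(t)\rightharpoonup0$ as $t\to0$. Thus, with weakly convergent integrals,
\begin{align}
      w(t)&=-i\int_0^te^{i(t-s)\Delta}f(s)ds=i\int_t^\infty e^{i(t-s)\Delta}f(s)ds,\label{eq:Duhamel}\\
      u(t)&=\int_0^t\im w(s)ds.\label{eq:u_from_w}
\end{align}

We need three elementary estimates. First, if $\mathfrak m(\xi_1)$ has bounded variation, the boundedness of the Hilbert transform and the dispersive estimate give
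\begin{align}\label{eq:BV}
      \|\mathfrak m(-i\pt_1)e^{i\tau\Delta}\|_{L^a\to L^b}\lesssim\left(\sup|\mathfrak m|+\mathrm{Var}\,\mathfrak m\right)|\tau|^{-2/b}.
\end{align}
Second,
\begin{align}\label{eq:HLS}
      \sup_{T>0}\Big\|\int_0^\infty|t-s|^{-2/b}\|g(s)\|_{L^a}ds\Big\|_{L^b(T,2T)}\lesssim[g]_a.
\end{align}
Indeed, the part $s\sim T$ is handled by the Hardy--Littlewood--Sobolev inequality, and the part $s\sim2^jT$ contributes $O(2^{-|j|/b}[g]_a)$. Third, for a cube $Q$ of side $\varrho$ and a.e.\ $t$,
\begin{align}\label{eq:cube}
      \int_Q|f|^adx\lesssim\int_{2Q}\left(|w|^b+\varrho^{-2b}|u|^b\right)dx.
\end{align}
This is scale invariant. For $\varrho=1$, it follows from $|f|^a=|u|^q$, the Gagliardo--Nirenberg inequality $\|u\|_{L^q(Q)}^q\lesssim\|u\|_{L^{p+1}(Q)}^{q-b}\|u\|_{W^{2,b}(Q)}^b$ and the interior estimate for $\Delta$.

\begin{lem}[Gaussian decay]\label{lem:Gaussian}
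There is $c>0$ such that $[e^{c|x|^2/t}w]_b+[e^{c|x|^2/t}f]_a<\infty$.
\end{lem}

\noindent
{\bf Proof.} Put $\alpha(R):=[1_{\{x_1>R\sqrt t\}}w]_b$ for $R\geq1$. By \eqref{eq:u_from_w}, $[1_{\{x_1>R\sqrt t\}}u/t]_b\lesssim\alpha(R)$. Summing \eqref{eq:cube} over cubes of side $\sqrt t$, we get
\begin{align}\label{eq:tail_f}
      [1_{\{x_1>(R+2)\sqrt t\}}f]_a\lesssim\alpha(R)^\gamma.
\end{align}
Fix $\vartheta\in(0,1)$ with $\vartheta^2\gamma>1$. We claim that
\begin{align}\label{eq:tail_w}
      \alpha(R)\lesssim[1_{\{x_1>\vartheta R\sqrt t\}}f]_a+e^{-(1-\vartheta)^2R^2/32}.
\end{align}

Consider $t=1$ and put $\tau:=1-s$. Let $\chi(\xi_1):=\pi^{-1/2}\int_{\xi_1-R/4}^\infty e^{-y^2}dy$. We use the first formula in \eqref{eq:Duhamel} for $\chi(-i\pt_1)w(1)$ and the second one for the rest. Accordingly, let $\chi_\tau:=\chi$ for $\tau>0$ and $\chi_\tau:=1-\chi$ for $\tau<0$. The part of $f(s)$ in $\{x_1>\vartheta R\sqrt s\}$ is estimated directly by \eqref{eq:BV}.

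For the other part, we conjugate by $e^{\beta x_1}$ with $\beta>0$. Up to a constant of modulus one, this replaces $\chi_\tau$ by $\mathfrak m(\xi_1)=\chi_\tau(\xi_1+i\beta)e^{2\tau\beta\xi_1}$. For real $\xi_1$, we have $|\chi_\tau(\xi_1+i\beta)|\leq e^{\beta^2}\chi_\tau(\xi_1)$ and $|\chi_\tau'(\xi_1+i\beta)|=e^{\beta^2}|\chi_\tau'(\xi_1)|$. A Gaussian integration then gives
\begin{align*}
      \sup|\mathfrak m|+\mathrm{Var}\,\mathfrak m\lesssim\exp\left(\tau\beta R/2+\beta^2(1+\tau^2)\right).
\end{align*}
Hence the norm of $\chi_\tau(-i\pt_1)e^{i\tau\Delta}$ from $L^a(x_1<\vartheta R\sqrt s)$ to $L^b(x_1>R)$ is at most $C|\tau|^{-2/b}$ times
\begin{align*}
      &\exp\Big(-\beta R\Big(\frac{1+s}2-\vartheta\sqrt s\Big)+\beta^2(1+\tau^2)\Big)\\
      &\qquad\leq\exp\Big(-\frac{1-\vartheta}2\beta R(1+s)+2\beta^2(1+s)^2\Big).
\end{align*}
The choice $\beta=(1-\vartheta)R/(8(1+s))$ produces the last term in \eqref{eq:tail_w}. Scaling gives the corresponding bound at every $t$, and \eqref{eq:HLS} proves the claim.

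By \eqref{eq:initial} and \eqref{eq:tail_w}, $\alpha(R)\to0$. Fix $\vartheta_1\in(0,\vartheta)$ with $\vartheta_1^2\gamma>1$. For large $R$, \eqref{eq:tail_f} and \eqref{eq:tail_w} give
\begin{align*}
      \alpha(R)\leq C\alpha(\vartheta_1R)^\gamma+Ce^{-2c_1R^2}.
\end{align*}
Choose $\eta>0$ with $C\eta^{\gamma-1}\leq1/2$. Then choose $R_0$ so large that $\alpha(R_0)\leq\eta/e$ and $Ce^{-c_1R_0^2}\leq\eta/2$, and put $c_2:=\min\{c_1,R_0^{-2}\}$. By induction, $\alpha(R)\leq\eta e^{-c_2R^2}$ for $R=R_0\vartheta_1^{-j}$, $j\geq0$. So $\alpha$ has Gaussian decay, and by \eqref{eq:tail_f} the same is true for the tail of $f$. The direction $e_1$ was arbitrary, and the lemma follows by summing over shells.
\qed \\

For $\beta,v>0$, we write $\varphi=\varphi_{\beta,v}:=\beta(x_1-vt)$. Since $\varphi\leq\frac{\beta}{4v}|x|^2/t$, Lemma \ref{lem:Gaussian} shows that $[e^\varphi w]_b+[e^\varphi f]_a<\infty$ when $\beta/v$ is small.

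\begin{lem}[Carleman estimate]\label{lem:Carleman}
Let $K>0$, and suppose that $[e^\varphi f]_a<\infty$ whenever $\beta/v<K$. Then $[e^\varphi w]_b\leq C_d[e^\varphi f]_a$ whenever $\beta/v<K$.
\end{lem}

\noindent
{\bf Proof.} Let $\beta/v<K$. Take $\eta>0$ so small that $\beta':=\beta/(1-\eta)$ and $v':=v-\eta$ satisfy $0<\beta'/v'<K$. Then
\begin{align*}
      e^\varphi|f|=(e^{\varphi_{\beta',v'}}|f|)^{1-\eta}(e^{c|x|^2/t}|f|)^\eta e^{-c\eta|x|^2/t-\beta\eta t}.
\end{align*}
By the H\"older inequality, the integral of $e^\varphi|f|$ over $(T,2T)\times\R^d$ is $O(T^{d/4}e^{-\beta\eta T})$. Hence $e^\varphi f\in L^1((0,\infty)\times\R^d)$, locally uniformly in $(\beta,v)$. In the same way, $e^\varphi w\in L^1$ if $\beta/v$ is small.

Let $\zeta=(\xi_1+i\beta,\xi')$ with $\xi\in\R^d$, and write $\zeta^2=\zeta\cdot\zeta$. By \eqref{eq:Duhamel}, Lemma \ref{lem:Gaussian} and analytic continuation, for a.e.\ $t$,
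\begin{align}\label{eq:complex}
      e^{it\zeta^2}\hat w(t,\zeta)=-i\int_0^te^{is\zeta^2}\hat f(s,\zeta)ds.
\end{align}
Note that $|e^{is\zeta^2-ix\cdot\zeta}|=e^{\beta(x_1-2\xi_1s)}$. Thus $\Phi(\zeta):=\int_0^\infty e^{is\zeta^2}\hat f(s,\zeta)ds$ converges, and is holomorphic in $\zeta_1$, on the sector $0<\beta<2K\xi_1$. If $\beta/\xi_1$ is small, the left side of \eqref{eq:complex} is integrable in $t$, so its limit $-i\Phi(\zeta)$ vanishes. Therefore $\Phi=0$ on the whole sector.

Now fix $\beta/v<K$. For $\xi_1>v/2$, we may replace $\int_0^t$ by $-\int_t^\infty$ in \eqref{eq:complex}. This gives
\begin{align*}
      (e^\varphi w)(t)&=-i\int_0^\infty\mathfrak m_{t-s}(-i\pt_1)e^{i(t-s)(\Delta+\beta^2)}(e^\varphi f)(s)ds,\\
      \mathfrak m_\tau(\xi_1)&:=\mathrm{sgn}(\tau)\,1_{\{\tau(2\xi_1-v)<0\}}\,e^{\beta\tau(2\xi_1-v)}.
\end{align*}
Since $|\mathfrak m_\tau|\leq1$ and $\mathrm{Var}\,\mathfrak m_\tau\leq2$, the lemma follows from \eqref{eq:BV} and \eqref{eq:HLS}.
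\qed

\begin{prop}[Rigidity]\label{prop:rigidity}
A solution with $m=0$ which satisfies \eqref{eq:selfsimilar} is identically zero.
\end{prop}

\noindent
{\bf Proof.} Suppose that $w\neq0$. Summing \eqref{eq:cube} over cubes of side $1/\beta$ with the weight $e^{b\varphi}$, we have
\begin{align}\label{eq:superlinear}
      [e^{\gamma\varphi}f]_a\lesssim\left([e^\varphi w]_b+\beta^2[e^\varphi u]_b\right)^\gamma.
\end{align}
By \eqref{eq:u_from_w}, $\|e^\varphi u(t)\|_{L^b}\leq\int_0^te^{-\beta v(t-s)}\|e^\varphi w(s)\|_{L^b}ds$. Splitting this integral at $s=T/2$ for $t\in(T,2T)$, we obtain
\begin{align}\label{eq:loss}
      \beta^2[e^\varphi u]_b\lesssim(\beta/v)[e^\varphi w]_b.
\end{align}

{\bf Step 1: the support.} Suppose that $[e^\varphi w]_b<\infty$ for all $\beta/v<K$. By \eqref{eq:superlinear}, \eqref{eq:loss} and Lemma \ref{lem:Carleman}, the same is true for all $\beta/v<\gamma K$. Hence these norms are finite for all $\beta$ and $v$. From now on, let $v=1$ and $h(\beta):=[e^\varphi w]_b$. The same estimates give
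\begin{align*}
      h(\gamma\beta)\leq C(\beta h(\beta))^\gamma,\qquad\beta\geq1.
\end{align*}
Put $D:=\gamma/(\gamma-1)$. If $C_1\geq1$ is large, then $h_1(\beta):=C_1\beta^Dh(\beta)$ satisfies $h_1(\gamma\beta)\leq h_1(\beta)^\gamma$. Thus $h(\gamma^j\beta)\leq h_1(\beta)^{\gamma^j}$ for all $j$. Let $L$ be the essential supremum of $x_1-t$ on the set $\{w\neq0\}$. Letting $j\to\infty$, we find that $L<\infty$ and
\begin{align}\label{eq:finite_order}
      e^{\beta L}\leq C_1\beta^Dh(\beta),\qquad\beta\geq1.
\end{align}
In other words, $w$ vanishes at most to a finite order at the edge of its support. \\

{\bf Step 2: vanishing to infinite order.} We show that $L\leq0$. Suppose that $L>0$. By \eqref{eq:u_from_w}, $u$ also vanishes for $x_1-t>L$. Put
\begin{align*}
      g(\beta):=e^{-\beta L}h(\beta),\qquad U(\beta):=\beta^2e^{-\beta L}[e^\varphi u]_b,\qquad\Theta:=g+U.
\end{align*}
These functions are locally bounded on $(0,\infty)$. By Lemma \ref{lem:Gaussian}, $w\in L^b(\{x_1-t>L/2\})$. Hence $g(\beta)\to0$ as $\beta\to\infty$, by dominated convergence. Lemma \ref{lem:Carleman} and \eqref{eq:superlinear} give
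\begin{align}\label{eq:g}
      g(\beta)\leq C\Theta(\beta/\gamma)^\gamma.
\end{align}

We next improve on \eqref{eq:loss}. For each $\eta>0$, there is $C_\eta$ such that every $y\in W^{2,b}_{\rm loc}(\R^d)$ vanishing on $\{x_1>0\}$ satisfies
\begin{align}\label{eq:elliptic}
      \|e^{x_1}y\|_{L^b}\leq\eta\|e^{x_1/2}y\|_{L^b}+C_\eta\|e^{x_1/2}\Delta y\|_{L^b}.
\end{align}
Indeed, the region $x_1<-R$ is harmless if $R$ is large. Cover the strip $|x_1|<R$ by cubes $Q$ of side $2R$ centered on $\{x_1=0\}$. For any $\eta'>0$,
\begin{align*}
      \|y\|_{L^b(Q)}\leq\eta'\|y\|_{L^b(2Q)}+C_{\eta',R}\|\Delta y\|_{L^b(2Q)}.
\end{align*}
If this failed, interior regularity and the Rellich theorem would produce a nonzero harmonic function on $2Q$ vanishing for $x_1>0$, which is absurd. Summing over $Q$, with $\eta'$ small depending on $R$ and $\eta$, we get \eqref{eq:elliptic}.

Applying a translated and rescaled form of \eqref{eq:elliptic} to $u(t)$, we obtain
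\begin{align}\label{eq:U}
      U(\beta)\leq4\eta\,U(\beta/2)+C_\eta\,g(\beta/2).
\end{align}
With $\eta=1/8$, this shows that $U(\beta)\to0$, and so $\Theta(\beta)\to0$. Now \eqref{eq:g} and \eqref{eq:U} imply that, for every $\eta>0$ and all $\beta$ large depending on $\eta$,
\begin{align*}
      \Theta(\beta)\leq6\eta\max\{\Theta(\beta/\gamma),\ \Theta(\beta/2),\ \Theta(\beta/(2\gamma))\}.
\end{align*}
Choose $\eta$ with $6\eta(2\gamma)^{D+1}\leq1$. Then $\beta^{D+1}\Theta(\beta)$ is bounded on $[1,\infty)$, by induction over intervals of ratio $\gamma$. This contradicts \eqref{eq:finite_order}. \\

We have proved that $w=0$ on $\{x_1>t\}$. The condition \eqref{eq:selfsimilar} is preserved by scalings and rotations. Hence $w=0$ on $\{x\cdot e>vt\}$ for all unit vectors $e$ and all $v>0$. So $w=0$, a contradiction.
\qed \\

\noindent
{\bf Proof of Theorems \ref{thm:main} and \ref{thm:odd}.} Assume \eqref{eq:fail}. Propositions \ref{prop:critical} and \ref{prop:reduction} give a nonzero solution satisfying \eqref{eq:selfsimilar}, and this is ruled out by Proposition \ref{prop:rigidity}. So \eqref{eq:fail} is false. Taking first $k=1$, we get $L_1^*=\mathcal E_1$. Taking then $k=2$, we get $L_2^*=\mathcal E_2$.

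Therefore every solution with data in $\A_k$ satisfies $\|u\|_{X_m(I)}\leq C_k(E)<\infty$. By Proposition \ref{prop:local} (i), it is global and $e^{it\omega}w(t)$ converges in $L^2$ as $t\to\pm\infty$. This is the asserted scattering in $\mathcal H_m$.
\qed

\end{document}
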